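\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{note}{Note}
\newtheorem*{notes}{Notes}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\d{{\rm d}}
\def\Sph{{\mathcal S}}
\def\P{{\mathbf p}}
\DeclareMathOperator\SO{SO}
\DeclareMathOperator\SU{SU}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\sind{s-ind}
\begin{document}

\title{Generic Singularities of Fueter Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
{\large\bf Abstract}
\end{center}

\noindent We study Fueter maps from a closed 3-manifold to a hyperk\"ahler manifold which have isolated conical singularities. For a generic Hamiltonian perturbation, every tangent map is shown to be an immersed stable sphere. Conversely, every immersed strictly stable Fueter sphere occurs for an open set of perturbations. Hence non-removable singularities cannot in general be perturbed away. They persist for certain K3 targets, and for the Atiyah--Hitchin bundle over $\Sph^3$ with any metric close to the round one.

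\section{Introduction}\label{s1}

The Fueter equation is a nonlinear Dirac equation for maps from a 3-manifold $M$ to a hyperk\"ahler manifold $X$. Its solutions generate the Floer theory of Hohloch, Noetzel and Salamon \cite{HNS}, and enter the proposals of Donaldson and Segal \cite{DS} for invariants in higher dimensions. The definitions are recalled in $\S$\ref{s2}.

For curved targets, the compactness theorems of Walpuski \cite{Walpuski} and Bellettini and Tian \cite{BT} allow two kinds of degeneration: bubbling and \emph{non-removable singularities}. The basic model for the second is a homogeneous map $x\mapsto\sigma(x/|x|)$, where $\sigma$ is a harmonic sphere satisfying a first-order equation. We call $\sigma$ a \emph{Fueter sphere}. Chen and Li \cite{ChenLi} found an example in the Atiyah--Hitchin manifold, and Foscolo and Trinca \cite{FT} constructed unstable ones. Esfahani \cite{Esfahani} showed that smooth sections of the charge two monopole bundle do not develop such singularities; see also \cite{EL}. Recently Rzemieniecki \cite{Rz} showed that bubbling is of infinite codimension in the Hamiltonian, under hypotheses which include the absence of non-removable singularities. These works leave open whether singular solutions disappear after a generic perturbation of the equation. We show that in general they do not, and we identify the conical singularities which can survive.

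Our method comes from Lotay's study \cite{Lotay} of asymptotically conical associative 3-folds. There the linearised operator is a self-adjoint Dirac operator, and a complex structure makes the spectrum on the link symmetric. As a result the index just above the rate $-1$ is one half of the multiplicity $\d(-1)$ of that rate, and the link determines the index at every other rate. For associative cones the translations have rate $0$, and this count leads to the stability index of Bera \cite{Bera}, modelled on that of Joyce \cite{Joyce}. For Fueter cones the translations have rate exactly $-1$, so they can cancel the term $\frac12\d(-1)$. The resulting \emph{stability index} of a Fueter sphere is
\begin{equation}\label{sind}
\sind(\sigma)=\frac12\,\d(-1)+\sum_{\mu\in(-1,0)}\d(\mu)-3,
\end{equation}
where the multiplicities $\d(\mu)$ are defined in $\S$\ref{s5}.

\medskip

We have three main theorems. The first restricts the singularities which occur generically.

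\begin{thm}\label{thm1}
Let $M$ be a closed 3-manifold with a frame $v$, let $X$ be hyperk\"ahler and let $k\in\N$. There is a residual set of families of Hamiltonians $H\in C^\infty(\R^k\times M\times X)$ with the following property. For every $t\in\R^k$, the tangent maps $\sigma_1,\dots,\sigma_m$ of any conically singular Fueter map for $(v,\nabla H_t)$, as in Definition \ref{csdfn}, satisfy
$$\sum_{i=1}^m\sind(\sigma_i)\leq k.$$
Moreover $\sind(\sigma)\geq b(\sigma)+\ind(\sigma)$, where $b(\sigma)$ is the total branching order and $\ind(\sigma)$ is the Morse index of the energy. In particular, for a generic Hamiltonian every tangent map is immersed and stable.
\end{thm}

The second is a converse.

\begin{thm}\label{thm2}
Suppose that $X$ contains a Fueter sphere $\sigma$ which is immersed and is strictly stable as a minimal surface. For every closed 3-manifold $M$ with a frame $v$ there is a Hamiltonian $H$ such that every pair $(v',Y')$ sufficiently close to $(v,\nabla H)$ admits a conically singular Fueter map. This map has exactly two singular points, with tangent maps $\sigma(x)$ and $\sigma(-x)$.

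There are hyperk\"ahler K3 surfaces which satisfy the hypothesis.
\end{thm}

The third shows the same phenomenon for the geometric equation, with no Hamiltonian term.

\begin{thm}\label{thm3}
Let $X$ be the double cover of the Atiyah--Hitchin manifold. For every smooth metric on $\Sph^3$ which is sufficiently $C^5$-close to the round metric, the bundle with fibre $X$ associated to the frame bundle has a Fueter section with exactly two non-removable singularities.
\end{thm}

\begin{remarks}\leavevmode
\begin{itemize}
\item[(a)] Theorem \ref{thm1} assumes no rate of convergence to the tangent maps and no nondegeneracy of them. It does not cover non-isolated singularities. We also do not decide whether a stable sphere which is not strictly stable persists.
\item[(b)] In our K3 and Atiyah--Hitchin examples the spheres are nontrivial in $\pi_2(X)$. The singular solutions are therefore not locally uniform limits, away from the singular points, of smooth ones, which agrees with \cite{Esfahani}. By Theorem \ref{thm1}, for a generic Hamiltonian a conical singularity of such a limit requires a null-homotopic immersed stable Fueter sphere. We do not know whether one exists.
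\item[(c)] Related results for second-order equations are the stability of singularities of minimizing maps to $\Sph^2$, due to Hardt and Lin \cite{HL}, and the non-persistence theorem for minimal submanifolds of Carlotto, Li and Wang \cite{CLW}. The countable covering used in $\S$\ref{s6a} is in the spirit of the latter.
\end{itemize}
\end{remarks}

The definitions are given in $\S$\ref{s2} and the function spaces in $\S$\ref{s3}. In $\S$\ref{s4} we write the equation as a map between these spaces, allowing the singular points to move. The index of its linearisation is computed in $\S$\ref{s5}. Theorem \ref{thm1} and the general part of Theorem \ref{thm2} are proved in $\S$\ref{s6}. The K3 examples and Theorem \ref{thm3} are treated in $\S$\ref{s7}.

\begin{notes}\leavevmode
\begin{itemize}
\item[(a)] Manifolds are connected, and $\N$ contains $0$.
\item[(b)] Spaces of smooth objects carry the topology of $C^\infty$ convergence on compact sets.
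\item[(c)] The letter $C$ denotes a constant which may change from line to line.
\end{itemize}
\end{notes}

\section{Conically singular Fueter maps}\label{s2}

Let $X$ have complex structures $I_1$, $I_2$ and $I_3=I_1I_2$. For $\xi\in\R^3$ put $I_\xi=\sum\xi_aI_a$, so that $I_\xi I_\eta=-\langle\xi,\eta\rangle+I_{\xi\times\eta}$.

\begin{dfn}\label{fueterdfn}
A \emph{parameter} is a pair $\P=(v,Y)$, where $v=(v_1,v_2,v_3)$ is a frame of $TM$ and $Y(x,y)\in T_yX$ depends smoothly on $(x,y)\in M\times X$. A map $u$ is a \emph{Fueter map} for $\P$ if
\begin{equation}\label{fueter}
\sum_{a=1}^3I_a\,du(v_a)-Y(x,u)=0.
\end{equation}
A \emph{Hamiltonian} $H\in C^\infty(M\times X)$ gives $Y=\nabla H$, the gradient along $X$. We give $M$ the metric and orientation in which $v$ is a positive orthonormal frame.
\end{dfn}

We need not assume, as is done in \cite{HNS}, that $v$ is divergence-free.

On the unit sphere $\Sph^2\subseteq\R^3$ we use the complex structure $x\times\cdot$, and $e_1$, $e_2=x\times e_1$ denotes an orthonormal tangent frame. We write $J=I_x$.

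\begin{dfn}\label{spheredfn}
A \emph{Fueter sphere} is a non-constant smooth map $\sigma:\Sph^2\to X$ such that $U(x)=\sigma(x/|x|)$ solves $\sum I_a\partial_aU=0$ on $\R^3\setminus\{0\}$. This means that $I_{e_1}d\sigma(e_1)+I_{e_2}d\sigma(e_2)=0$, or equivalently
\begin{equation}\label{sphere}
d\sigma(x\times\xi)=-J\,d\sigma(\xi)\qquad\text{for all }\xi\in T_x\Sph^2.
\end{equation}
\end{dfn}

If $\sigma(x)$ is a Fueter sphere then so is $\sigma(-x)$. For any map $U$ on an open set of $\R^3$, the symmetry of $\nabla dU$ gives
\begin{equation}\label{tension}
\sum_aI_a\nabla_a\Big(\sum_bI_b\partial_bU\Big)=-\sum_a\nabla_a\partial_aU.
\end{equation}
Hence a Fueter sphere is harmonic, and by \eqref{sphere} it is a conformal branched minimal immersion.

\begin{dfn}\label{csdfn}
Let $p_1,\dots,p_m\in M$ be distinct, with $m\geq1$, and let $M^\circ$ be their complement. Choose coordinates centred at each $p_i$ with $\partial_a=v_a$ at $p_i$. A smooth Fueter map $u:M^\circ\to X$ is \emph{conically singular} if there are non-constant maps $\sigma_i:\Sph^2\to X$ such that, in these coordinates, $u(rx)\to\sigma_i(x/|x|)$ in $C^1$ on $\{\frac12\leq|x|\leq2\}$ as $r\to0$. The $\sigma_i$ are the \emph{tangent maps} of $u$.
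\end{dfn}

Such a map has finite energy and has no continuous extension to any $p_i$. Its tangent maps are Fueter spheres.

\begin{note}
In coordinates on $X$, \eqref{fueter} is a first-order elliptic system whose coefficients depend only on $x$ and $u$. Since $W^{1,4}\subseteq C^{0,1/4}$, Schauder theory turns $W^{1,4}$ bounds on the rescaled maps $u(rx)$ into bounds on all their derivatives. Thus $C^0$ convergence with such bounds implies smooth convergence. In particular the convergence in Definition \ref{csdfn} is smooth.
\end{note}

In dimension four, Fueter spheres can be recognised topologically. This is known from Webster's formula \cite{Webster} and is used in \cite{FT}. We include the proof to fix the signs.

\begin{lem}\label{twistor}
Let $\dim X=4$ and let $\Sigma$ be an oriented immersed minimal sphere whose normal bundle $N$ has Euler number $-4$. Define $a:\Sigma\to\Sph^2$ by requiring that $I_a$ be the positive rotation by $\pi/2$ on $T\Sigma$. Then $a$ is a diffeomorphism and $a^{-1}$ is a Fueter sphere.
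\end{lem}

\begin{proof}
Let $f_1$, $f_2=I_af_1$ be an orthonormal frame on $\Sigma$. Let $h$ be the second fundamental form and put $a_j=da(f_j)$. The normal parts of the derivatives of $f_2=I_af_1$ give
$$I_{a_1}f_1=h_{12}-I_ah_{11},\qquad I_{a_2}f_1=h_{22}-I_ah_{12}.$$
As $h_{22}=-h_{11}$, we get $a_2=-a\times a_1$, so $a$ is antiholomorphic. The map $(f,\xi)\mapsto I_\xi f$ gives an isomorphism of complex line bundles
\begin{equation}\label{normal}
N\cong\overline{T\Sigma}\otimes a^*T\Sph^2.
\end{equation}
Hence $-4=-2+2\deg a$. So $a$ is an anticonformal diffeomorphism, and its inverse satisfies \eqref{sphere}.
\end{proof}

\section{Weighted Banach spaces}\label{s3}

Fix a smooth positive function $\rho$ on $M^\circ$ which equals $r=|x|$ near each $p_i$.

\begin{dfn}
For $q>1$, $l\in\N$ and $\mu\in\R$, the space $L^q_{l,\mu}$ consists of the sections $w$ of a Euclidean bundle with connection over $M^\circ$ for which the norm
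$$\|w\|_{L^q_{l,\mu}}=\Big(\sum_{j=0}^l\int|\rho^{j-\mu}\nabla^jw|^q\rho^{-3}\Big)^{1/q}$$
is finite.
\end{dfn}

We shall use three elementary facts. First, $|w|\leq C\rho^\mu\|w\|_{L^4_{1,\mu}}$. Second, bounded sections lie in $L^q_{0,\mu-1}$ when $\mu<1$. Third, if $|w|+\rho|\nabla w|$ is bounded then $w\in L^q_{1,\mu}$ for all $\mu<0$.

We also need the following case of the theory of Lockhart and McOwen \cite{LM}.

\begin{thm}\label{LMthm}
Let $P$ be a first-order elliptic operator on $M^\circ$. Suppose that at each $p_i$ the coefficients of $rP$ converge, with all their scale-invariant derivatives, to those of $J(r\partial_r+1-A_i)$. Here $J$ is a bundle isometry and $A_i$ is a self-adjoint elliptic operator on $\Sph^2$. Put $n(\mu)=\sum_i\dim\Ker(A_i-\mu-1)$, and call $\mu$ \emph{critical} if $n(\mu)\neq0$. Let $\mu<\mu'$ be non-critical.
\begin{itemize}
\item[\rm(i)] The map $P:L^q_{1,\mu}\to L^q_{0,\mu-1}$ is Fredholm. Its index $\ind_\mu(P)$ is independent of $q$. Its cokernel is dual to the kernel of the formal adjoint at the weight $-2-\mu$ and the conjugate exponent.
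\item[\rm(ii)] We have $\ind_\mu(P)-\ind_{\mu'}(P)=\sum_{\nu\in(\mu,\mu')}n(\nu)$.
\item[\rm(iii)] Each model operator $J(\partial_r+(1-A_i)/r)$ is an isomorphism from $L^q_{1,\mu}$ to $L^q_{0,\mu-1}$ on $\R^3\setminus\{0\}$, where $\rho=r$.
\end{itemize}
\end{thm}

No logarithmic solutions contribute in (ii), because the $A_i$ are self-adjoint.

\section{The deformation problem}\label{s4}

Let $u$ be a conically singular Fueter map for $\P=(v,Y)$. Fix a compact neighbourhood $K\subseteq X$ of the closure of its image. Norms of parameters are taken over $M$ and $M\times K$.

\subsection{Moving the singular points}\label{s4a}

Let $\chi_i$ be a cut-off function in the chart at $p_i$, equal to $1$ near $p_i$, and choose these with disjoint supports. Let $z=(z_1,\dots,z_m)\in\R^{3m}$ be small and let $v'$ be a frame near $v$. Write $T_i$ for the matrix of $v'$ at the point $z_i$ of the $i$th chart. Then
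$$\Phi_{z,v'}(x)=x+\chi_i(x)\big(z_i+(T_i-1)x\big),$$
extended by the identity, is a diffeomorphism of $M$. It takes $p_i$ to $z_i$, and the pulled-back frame $\Phi_{z,v'}^*v'$ equals $v$ at each $p_i$.

A map $u'$ is a conically singular Fueter map for $\P'=(v',Y')$, with singular points $z_i$, if and only if $u'\circ\Phi_{z,v'}$ is one for $\Phi_{z,v'}^*\P'$, with singular points $p_i$. The two maps have the same tangent maps.

\subsection{The deformation map}\label{s4b}

Let $\mathcal P$ be the affine space of $C^2$ parameters $\P'=(v',Y')$ with $v'=v$ at every $p_i$. For a small section $w$ of $u^*TX$, evaluate the left side of \eqref{fueter} for $\P'$ on the map $\exp_uw$. Parallel transport the result back to $u^*TX$ and call it $F(w,\P')$. Then
\begin{equation}\label{Fform}
F(w,\P')=\sum_a\Big(A_a(u,w)\,du(v'_a)+B_a(u,w)\nabla_{v'_a}w\Big)-E(u,w)\,Y'(x,\exp_uw),
\end{equation}
where $A_a$, $B_a$ and $E$ are smooth bundle maps depending only on $X$. We have $F(0,\P)=0$, and the derivative of $F$ in $w$ at this point is
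\begin{equation}\label{Ddfn}
Dw=\sum_aI_a\nabla_{v_a}w-\nabla_wY.
\end{equation}

\begin{lem}\label{estimate}
\leavevmode
\begin{itemize}
\item[\rm(i)] If $\eta=\sup(|w|+\rho|\nabla w|)+\|\P'-\P\|_{C^2}$ is small, then pointwise
$$\big|(dF_{(w,\P')}-dF_{(0,\P)})(\dot w,\dot\P)\big|\leq C\eta\big(\rho^{-1}|\dot w|+|\nabla\dot w|+\|\dot\P\|_{C^2}\big).$$
\item[\rm(ii)] For $\delta\in(0,1)$, $F$ is a $C^1$ map from a neighbourhood of $(0,\P)$ in $L^4_{1,\delta}\times\mathcal P$ to $L^4_{0,\delta-1}$.
\end{itemize}
\end{lem}

\begin{proof}
We have $|du|\leq C/\rho$. A tangent vector $\dot\P=(\dot v,\dot Y)$ to $\mathcal P$ satisfies $|\dot v|\leq C\rho\|\dot\P\|_{C^2}$, since $\dot v$ vanishes at the $p_i$. Thus $du(\dot v_a)$ is bounded. Differentiating \eqref{Fform} term by term gives (i).

The same bounds show that $|F(w,\P')|\leq C(\rho^{-1}|w|+|\nabla w|+\|\P'-\P\|_{C^2})$, so $F$ takes values in $L^4_{0,\delta-1}$. The expression \eqref{Fform} is affine in $\nabla w$, with coefficients that are $C^2$ functions of $w$, and $L^4_{1,\delta}$ embeds in the bounded continuous sections. This gives (ii).
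\end{proof}

\begin{dfn}\label{Gdfn}
For any parameter $\P'=(v',Y')$ which is $C^3$-close to $\P$, the \emph{deformation map} is
$$G(w,z,\P')=F\big(w,\Phi_{z,v'}^*\P'\big).$$
\end{dfn}

For $\delta\in(0,1)$ this is a $C^1$ function of $(w,z,\P')\in L^4_{1,\delta}\times\R^{3m}\times C^3$. If $\P'$ is smooth, a zero of $G$ gives a conically singular Fueter map for $\P'$ with the same tangent maps as $u$. This follows from the note in $\S$\ref{s2}, since $w=O(\rho^\delta)$.

Let $\xi_z$ be the vector field $\frac{d}{dt}\Phi_{tz,v}|_{t=0}$. The map $u\circ\Phi_{tz,v}$ is a Fueter map for $\Phi_{tz,v}^*\P$. Differentiating this statement in $t$ shows that the derivative of $G$ in $(w,z)$ at $(0,0,\P)$ is
\begin{equation}\label{dG}
(w,z)\longmapsto D\big(w-du(\xi_z)\big).
\end{equation}
At $p_i$ the section $r\,du(\xi_z)$ converges to $d\sigma_i(z_i^\top)$, where $\top$ denotes projection to $T\Sph^2$. This limit is nonzero when $z_i\neq0$. We may therefore identify \eqref{dG} with $D$ acting on
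$$W_\delta=L^4_{1,\delta}\oplus\{du(\xi_z):z\in\R^{3m}\}.$$

\section{The Dirac operator}\label{s5}

Let $\sigma$ be a Fueter sphere. Define an elliptic operator on $\sigma^*TX$ by
$$D_\sigma\phi=\phi+J\sum_{a=1}^2I_{e_a}\nabla_{e_a}\phi=\phi+\sum_{a=1}^2I_{x\times e_a}\nabla_{e_a}\phi.$$
The linearisation of the flat Fueter equation at $U(x)=\sigma(x/|x|)$ is then
\begin{equation}\label{D0}
D_0=\sum_{a=1}^3I_a\nabla_a=J\Big(\partial_r+\frac{1-D_\sigma}{r}\Big).
\end{equation}
So $r^\mu\phi$ lies in the kernel of $D_0$ exactly when $D_\sigma\phi=(\mu+1)\phi$.

\begin{dfn}
Set $\d(\mu)=\dim\Ker(D_\sigma-\mu-1)$, and define $\sind(\sigma)$ by \eqref{sind}.
\end{dfn}

\begin{lem}\label{link}
The operator $D_\sigma$ is self-adjoint and anticommutes with $J$. The Jacobi operator of $\sigma$ as a harmonic map is $D_\sigma^2-D_\sigma$. Consequently
$$\ind(\sigma)=\sum_{\mu\in(-1,0)}\d(\mu),$$
and the nullity of $\sigma$ is $\d(-1)+\d(0)$.
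\end{lem}

\begin{proof}
At the centre of a geodesic frame, $\sum_a\partial_{e_a}(x\times e_a)=0$. As each $I_\xi$ is skew, integration by parts shows that $D_\sigma$ is self-adjoint.

Put $P=\sum I_{e_a}\nabla_{e_a}$. Since $\nabla_{e_a}J=I_{e_a}$, we have $P(J\phi)=-2\phi-JP\phi$. Hence $D_\sigma J\phi=-J\phi+P\phi=-JD_\sigma\phi$.

Linearising \eqref{tension} at $U$ shows that $D_0^2$ is the Jacobi operator of $U$. On a section independent of $r$, this is $r^{-2}$ times the Jacobi operator of $\sigma$. On the other hand, \eqref{D0} gives
$$D_0^2\phi=-\Big(\partial_r+\frac{1+D_\sigma}r\Big)\frac{1-D_\sigma}r\,\phi=\frac{D_\sigma^2-D_\sigma}{r^2}\,\phi.$$
Finally, $s^2-s$ is negative exactly for $s\in(0,1)$ and vanishes exactly for $s=0,1$.
\end{proof}

We can now relate the stability index to the geometry of the sphere.

\begin{prop}\label{bounds}
Every Fueter sphere satisfies $\sind(\sigma)\geq b(\sigma)+\ind(\sigma)$. If $\sigma$ is immersed and is strictly stable as a minimal surface, then $\d(-1)=6$ and $\d(\mu)=0$ for $\mu\in(-1,0]$. In that case $\sind(\sigma)=0$.
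\end{prop}

\begin{proof}
Translating $U$ in the direction $e\in\R^3$ gives the solution $r^{-1}d\sigma(e^\top)$ of $D_0w=0$. So $\phi_0=d\sigma(e^\top)$ lies in $\Ker D_\sigma$, and by Lemma \ref{link} so does $J\phi_0$.

The field $e^\top$ is conformal. Near a point where it is nonzero, any conformal vector field has the form $\xi=he^\top+h'\,x\times e^\top$ with $\nabla h'=x\times\nabla h$. By \eqref{sphere}, $d\sigma(\xi)=h\phi_0-h'J\phi_0$. Therefore
$$D_\sigma d\sigma(\xi)=I_{x\times\nabla h}\phi_0-I_{x\times\nabla h'}J\phi_0=I_{x\times\nabla h}\phi_0-I_{\nabla h'}\phi_0=0.$$
As $\sigma$ is harmonic, $\partial\sigma$ is a holomorphic section which vanishes on the branch divisor. Hence $d\sigma(\xi)$ is smooth for every meromorphic vector field $\xi$ whose poles are bounded by that divisor. These fields form a space of complex dimension $3+b(\sigma)$. Thus $\d(-1)\geq6+2b(\sigma)$, and the inequality follows from Lemma \ref{link}.

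Now let $\sigma$ be immersed and strictly stable. Energy is at least area, with equality at the conformal map $\sigma$. So the second variation of energy in a direction $\phi$ is at least the second variation of area in the direction of the normal part of $\phi$. It is therefore non-negative, and vanishes only if $\phi=d\sigma(\xi)$ is tangential. For such $\phi$ it is a positive multiple of $\int|\bar\partial\xi|^2$. Hence the index is $0$ and the nullity is $6$. Lemma \ref{link} and the bound $\d(-1)\geq6$ complete the proof.
\end{proof}

We return to the conically singular map $u$ of $\S$\ref{s4}. Near $p_i$ we identify $u^*TX$ with $\sigma_i^*TX$ by parallel transport. Then Theorem \ref{LMthm} applies to $D$, with $A_i=D_{\sigma_i}$. The next argument is the one used in \cite[$\S$6]{Lotay}.

\begin{prop}\label{index}
Let $\mu\in(-1,0)$ be such that $[\mu,0)$ contains no critical rate. Then
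$$\ind_\mu(D)=-\sum_{i=1}^m\big(\sind(\sigma_i)+3\big).$$
If all the $\sigma_i$ are immersed and strictly stable, then $D:W_\delta\to L^4_{0,\delta-1}$ is Fredholm of index zero for small $\delta>0$.
\end{prop}

\begin{proof}
By \eqref{Ddfn}, $D^*-D$ is a bounded bundle map. It is therefore compact from $L^q_{1,\nu}$ to $L^q_{0,\nu-1}$, and $D$ and $D^*$ have the same index at each non-critical weight. For small $\epsilon>0$, Theorem \ref{LMthm}(i) then gives $\ind_{-1-\epsilon}(D)=-\ind_{-1+\epsilon}(D)$. By Theorem \ref{LMthm}(ii) these two numbers differ by $n(-1)$, so
$$\ind_{-1+\epsilon}(D)=-\tfrac12\,n(-1).$$
Crossing the critical rates in $(-1,0)$ gives the formula.

In the strictly stable case, Proposition \ref{bounds} shows that $(-1,\delta]$ contains no critical rate for small $\delta$. So the index on $L^4_{1,\delta}$ is $-3m$, and $W_\delta$ has $3m$ further dimensions.
\end{proof}

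\section{Generic singularities}\label{s6}

\subsection{Spheres of positive stability index}\label{s6a}

The tangent maps may be degenerate, and then nearby solutions need not differ from $u$ by a decaying section. We therefore use a negative weight. The nonlinear map is not defined on the whole of that space, so we compare pairs of solutions instead of applying the Sard--Smale theorem.

\begin{proof}[Proof of Theorem \ref{thm1}]
The inequality for $\sind(\sigma)$ is in Proposition \ref{bounds}. Put $\mathcal H=C^\infty(\R^k\times M\times X)$. We must show that the set of $H\in\mathcal H$ which admit a solution with $\sum\sind(\sigma_i)>k$, for some $t$, is meagre.

\emph{Step 1: localisation.} The space of configurations of $m$ points is covered by countably many of the families $\Phi_{z,v}(p_1),\dots,\Phi_{z,v}(p_m)$. So we may fix $m$ and one such family. Write $y=(t,z)\in\R^{k+3m}$ and $\P(y,H)=\Phi_{z,v}^*(v,\nabla H_t)$.

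Let $\mathcal B$ be the set of triples $(H,y,U)$, where $U$ is a conically singular Fueter map for $\P(y,H)$, with singular points $p_i$ and with $\sum\sind(\sigma_i)>k$. Embed $X$ in a Euclidean space. Both $U$ and $\rho\,dU$ extend continuously to the compact manifold obtained by replacing each $p_i$ with its sphere of directions. Using uniform convergence of these extensions, $\mathcal B$ becomes a separable metric space. By the Lindel\"of property, it suffices to show that each point $(H_0,y_0,u)\in\mathcal B$ has a neighbourhood whose image in $\mathcal H$ is nowhere dense.

\emph{Step 2: the linear problem.} Apply $\S$\ref{s4b} to $u$ and $\P(y_0,H_0)$, and choose $\mu$ as in Proposition \ref{index}. For $h\in\mathcal H$ let $\|h\|$ be the $C^4$ norm over $\bar B\times M\times K$, where $B$ is a ball about $t_0$. The map $(y,H)\mapsto\P(y,H)\in\mathcal P$ is $C^1$ for this seminorm. Write the derivative of $F(w,\P(y,H))$ at $(0,y_0,H_0)$ as
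$$(a,h)\longmapsto La+Rh,\qquad a=(\dot w,\dot y)\in L^4_{1,\mu}\oplus\R^{k+3m}.$$
By Proposition \ref{index}, $L$ is a Fredholm map to $L^4_{0,\mu-1}$ of index $k-\sum\sind(\sigma_i)<0$.

The section $Rh$ is $-\nabla h_{t_0}$ evaluated along the graph of the solution. Every smooth section with compact support in $M^\circ$ has this form, so $R$ has dense image. Choose a finite-dimensional space $\mathcal E\subseteq\mathcal H$ which $R$ maps isomorphically onto a complement of the image of $L$. Then
$$\dim\mathcal E>\dim\Ker L.$$
Define a projection $\pi:\mathcal H\to\mathcal E$ by requiring that $R(h-\pi h)$ lie in the image of $L$. It is continuous for $\|\cdot\|$. Let $\kappa$ be a bounded projection onto $\Ker L$. The map $(a,e)\mapsto(La+Re,\kappa a)$, with $e\in\mathcal E$, is an isomorphism. Hence
\begin{equation}\label{apriori}
\|a\|+\|\pi h\|\leq C\big(\|La+Rh\|+\|\kappa a\|+\|h-\pi h\|\big).
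\end{equation}

\emph{Step 3: comparison of solutions.} Fix $\epsilon>0$. A point of $\mathcal B$ near $(H_0,y_0,u)$ has $U=\exp_uw$ with $\sup(|w|+\rho|\nabla w|)$ small. In particular $w\in L^4_{1,\mu}$, because $\mu<0$. Take two points of a small neighbourhood $\mathcal N$, and let $a$ and $h$ be the differences of their values of $(w,y)$ and of $H$.

The map $F$ vanishes at both points. We integrate its derivative along the segment joining them and use Lemma \ref{estimate}(i). If $\mathcal N$ is small enough, this gives
$$\|La+Rh\|\leq\epsilon\big(\|a\|+\|h\|\big).$$
For small $\epsilon$ we can absorb this term in \eqref{apriori}, and we obtain
$$\|\pi h\|\leq C\big(\|\kappa a\|+\|h-\pi h\|\big).$$
Thus on $\mathcal N$ we have $\pi H=\Lambda\big(\kappa(w,y-y_0),H-\pi H\big)$ for a Lipschitz map $\Lambda$, defined on a subset of $\Ker L\times\Ker\pi$. Extend $\Lambda$, one component at a time, to a Lipschitz map on the whole product.

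The values $\kappa(w,y-y_0)$ lie in a closed ball $Z\subseteq\Ker L$. So the image of $\mathcal N$ in $\mathcal H$ is contained in
$$\big\{H:\pi H\in\Lambda\big(Z\times\{H-\pi H\}\big)\big\}.$$
This set is closed because $Z$ is compact. It meets each translate of $\mathcal E$ in a Lipschitz image of $Z$, which has measure zero since $\dim Z<\dim\mathcal E$. It therefore has empty interior.
\end{proof}

\subsection{Strictly stable spheres}\label{s6b}

We next prove the first assertion of Theorem \ref{thm2}.

\begin{prop}\label{persist}
Let $\sigma$ be an immersed strictly stable Fueter sphere in $X$, and let $v$ be a frame on $M$. There are a Hamiltonian $H$ and a conically singular Fueter map $u$ for $(v,\nabla H)$, with tangent maps $\sigma(x)$ and $\sigma(-x)$, such that $D:W_\delta\to L^4_{0,\delta-1}$ is an isomorphism for some small $\delta>0$. Every parameter $C^3$-close to $(v,\nabla H)$ then admits a conically singular Fueter map with these tangent maps.
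\end{prop}

\begin{proof}
Fix distinct points $p_1,p_2\in M$, and put $\sigma_1(x)=\sigma(x)$ and $\sigma_2(x)=\sigma(-x)$. Choose $\delta$ as in Proposition \ref{index}.

\emph{Step 1: local solutions.} In the chart at $p_i$, the rescaled frames $v(rx)$ converge to the constant frame on the unit ball as $r\to0$, and they agree with it at $0$. Consider the map $F$ of $\S$\ref{s4b} on the punctured unit ball, based at $\sigma_i(x/|x|)$ with $Y=0$. Its derivative $D_0$ has a bounded right inverse at the weight $\delta$. To see this, extend the right-hand side by zero and apply Theorem \ref{LMthm}(iii). By Lemma \ref{estimate}(ii) and the implicit function theorem, there is a solution for the frame $v(rx)$ when $r$ is small. Scaling back gives a Fueter map $u_i$ for $(v,0)$ on a punctured neighbourhood of $p_i$, with tangent map $\sigma_i$.

\emph{Step 2: a global solution.} The maps $x/|x|$ and $-x/|x|$ have opposite degrees. So there is a smooth map $\nu:M^\circ\to\Sph^2$ which equals the first near $p_1$ and the second near $p_2$, and is constant outside a ball containing both points. Near $p_i$ the maps $\sigma\circ\nu$ and $u_i$ are uniformly close. Interpolating between them gives a smooth map $u:M^\circ\to X$ which equals $u_i$ near $p_i$.

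The section $\psi=\sum I_a\,du(v_a)$ has compact support in $M^\circ$. For $y$ near $u(x)$ write $\eta=\exp_{u(x)}^{-1}y$. Define $H(x,y)=\langle\psi(x),\eta\rangle$, multiplied by a cut-off function of $|\eta|$. Then $H$ is smooth on $M\times X$, and $u$ is a Fueter map for $(v,\nabla H)$.

\emph{Step 3: invertibility.} By Proposition \ref{index}, $D$ has index zero on $W_\delta$. Suppose that it has a nonzero kernel element $a$. Then some nonzero solution $b$ of $D^*b=0$ annihilates its image. The squares of $D$ and $D^*$ have scalar principal symbol. By unique continuation \cite{Aronszajn}, neither $a$ nor $b$ vanishes on an open set, so both are nonzero at some point. Hence there is a symmetric endomorphism $Q$ of $u^*TX$, with compact support in $M^\circ$, such that $\int\langle Qa,b\rangle\neq0$.

Add $\frac s2\langle Q\eta,\eta\rangle$, cut off as before, to $H$. The map $u$ remains a solution, $W_\delta$ is unchanged, and $D$ becomes $D-sQ$. For small $s$, the kernel of $D-sQ$ is isomorphic to the kernel of a linear map from $\Ker D$ to the cokernel of $D$. This map has the form $-sQ_0+O(s^2)$, where $Q_0$ is induced by $Q$ and is nonzero. So the dimension of the kernel drops for small $s\neq0$. After finitely many such changes, $D$ is an isomorphism.

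The last assertion now follows from the implicit function theorem applied to $G$, by \eqref{dG}.
\end{proof}

\section{Examples}\label{s7}

\subsection{K3 surfaces}

Let $X_{\rm AH}$ be the simply connected double cover of the Atiyah--Hitchin manifold \cite{AH}. It carries an isometric action of $\SO(3)$ with
\begin{equation}\label{permute}
dR\circ I_\xi=I_{R\xi}\circ dR\qquad\text{for }R\in\SO(3).
\end{equation}
Micallef and Wolfson \cite[Proposition 5.5]{MW} showed that its two-dimensional orbit is a strictly stable minimal sphere of self-intersection $-4$.

Foscolo \cite[Theorem 7.1 and its proof]{Foscolo} constructed hyperk\"ahler metrics on the K3 surface containing a small perturbation of this sphere. It is again embedded, minimal and strictly stable, with self-intersection $-4$. By Lemma \ref{twistor} it can be parametrised as a Fueter sphere. Together with Proposition \ref{persist}, this completes the proof of Theorem \ref{thm2}.

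In contrast, the Fueter spheres of \cite{FT} are unstable for area, and hence for energy \cite{EM}. By Theorem \ref{thm1} they do not occur as tangent maps for a generic Hamiltonian.

\subsection{The Atiyah--Hitchin bundle}

From now on $X=X_{\rm AH}$. Lemma \ref{twistor} parametrises its minimal sphere as an $\SO(3)$-equivariant Fueter sphere $\sigma$. Let $K_\xi$ be the Killing field generated by rotation about $\xi\in\R^3$.

An oriented Riemannian 3-manifold $(M,g)$ has an associated bundle with fibre $X$, equipped with the Levi-Civita connection. In a positive orthonormal frame $v$, with connection form $\theta\in\Omega^1(\R^3)$, a section is a map $u$ to $X$ and $\nabla u=du+K_\theta(u)$. It is a \emph{Fueter section} if
$$\mathfrak F_g(u):=\sum_aI_a\nabla_{v_a}u=0.$$
This is \eqref{fueter} with $Y=-\sum I_aK_{\theta(v_a)}$.

Let $g_0$ be the round metric on $\Sph^3=\SU(2)$. In polar coordinates $(r,x)$ about the identity $p_1$ it is $dr^2+f^2g_{\Sph^2}$, where $f=\sin r$. Let $p_2=-p_1$. By equivariance, the unit vector field $\partial_r$ defines a section $u=\sigma(\partial_r)$ over $M^\circ$. We regard $u$ as a map to $X$ using a left-invariant frame.

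\begin{lem}\label{round}
The section $u$ is a conically singular Fueter section, with tangent maps $\sigma(x)$ and $\sigma(-x)$. For small $\delta>0$, the kernel of $D$ on $W_\delta$ is the 3-dimensional space
$$\mathcal K=\{du(\xi):\xi\text{ a right-invariant vector field}\}.$$
The image of $D$ is the annihilator of $\mathcal K$ under the $L^2$ pairing.
\end{lem}

\begin{proof}
For the computation we use the orthonormal trivialisation of $TM^\circ$ which sends $\partial_r$ to $x$ and $f^{-1}e_a$ to $e_a$. Its connection form satisfies $\theta(\partial_r)=0$ and $\theta(e_a)=(f'-1)\,x\times e_a$. The Fueter operator is therefore
$$J\partial_ru+\frac1f\sum_{a=1}^2I_{e_a}\big(du(e_a)+(f'-1)K_{x\times e_a}(u)\big).$$
In this trivialisation $u=\sigma(x)$, and $K_{x\times e_a}(\sigma(x))=d\sigma(e_a)$. So $u$ is a solution by Definition \ref{spheredfn}. Near $p_1$ the field $\partial_r$ points away from the singular point, and near $p_2$ it points towards it. This gives the tangent maps.

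The linearisation is
$$D=J\partial_r+\frac1f\big(J(1-D_\sigma)+(f'-1)B\big),\qquad B\phi=\sum_{a=1}^2I_{e_a}\nabla_\phi K_{x\times e_a}.$$
We claim that $B=J$. Differentiating \eqref{permute} gives $[\nabla K_\xi,I_\eta]=I_{\xi\times\eta}$, and hence $BJ+JB=-2$. The circle fixing $x$ acts $J$-linearly on $T_{\sigma(x)}X$. By \eqref{sphere} and \eqref{normal}, its weights are $-1$ and $2$. No two of these sum to zero, so an equivariant endomorphism has no antilinear part. Thus $BJ=JB$, and the claim follows. We conclude that
\begin{equation}\label{Dround}
D=J\Big(\partial_r+\frac{f'-D_\sigma}f\Big).
\end{equation}
By Lemma \ref{link}, this operator is formally self-adjoint.

Expand a solution of $Dw=0$ in eigensections of $D_\sigma$. The component with eigenvalue $s$ is a multiple of $\tan^s(r/2)/\sin r$. Elements of $W_\delta$ are $O(1/\rho)$ at both poles, which forces $s=0$. Their leading term at $p_1$ has the form $r^{-1}d\sigma(e^\top)$. Hence every kernel element is $d\sigma(e^\top)/\sin r$ for some $e\in\R^3$, and the kernel has dimension at most $3$.

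A right-invariant field $\xi$ generates isometries which preserve the left-invariant frame, so $D(du(\xi))=0$. Near each pole $\xi=\xi_z+O(\rho^2)$ for a suitable $z$, so $du(\xi)\in W_\delta$. This identifies the kernel with $\mathcal K$.

Finally, let $w\in W_\delta$ and $b=d\sigma(e^\top)/\sin r$. By \eqref{Dround}, $\int\langle Dw,b\rangle$ is a sum of boundary terms at the poles, each of the form
$$\int_{\Sph^2}\big\langle J\,d\sigma(z^\top),d\sigma(e^\top)\big\rangle\qquad\text{with }z\in\R^3.$$
This is an $\SO(3)$-invariant skew form in $z$ and $e$, so it vanishes. Thus $\mathcal K$ annihilates the image of $D$. The image has codimension $3$ by Proposition \ref{index}, so it is the whole annihilator.
\end{proof}

The round metric therefore has a 3-parameter family of singular solutions, obtained by moving $p_1$, and a 3-dimensional obstruction space. We remove the obstruction with an action functional like that of \cite{HNS}.

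\begin{proof}[Proof of Theorem \ref{thm3}]
For $g$ near $g_0$, let $v(g)$ be the $g$-orthonormal frame obtained from the left-invariant one by the Gram--Schmidt process. Let $\P(g)$ be the resulting parameter. This construction commutes with left translations $\ell_p$, and it is smooth as a map from $C^4$ metrics to $C^3$ parameters.

\emph{Step 1: reduction to finite dimensions.} Choose a 3-dimensional space $\mathcal O$ of smooth sections of $u^*TX$ which pairs nondegenerately with $\mathcal K$. We take these sections to be supported in a compact set disjoint from the supports of the $\chi_i$. By Lemma \ref{round}, $\mathcal O$ is a complement to the image of $D$, and $\{z_1=0\}$ is a complement to $\mathcal K$ in $W_\delta$. The implicit function theorem gives unique small $w$, $z$ and $o\in\mathcal O$, depending in a $C^1$ way on $g$, with
$$z_1=0,\qquad G(w,z,\P(g))=o.$$
Put $u_g=(\exp_uw)\circ\Phi_{z,v(g)}^{-1}$ and write $o=o(g)$. Then $\mathfrak F_g(u_g)$ is the parallel transport of $o(g)$. If $o(g)=0$, then $u_g$ is a conically singular Fueter section with two singular points.

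Now fix a smooth metric $g$ which is $C^5$-close to $g_0$. For $p\in\SU(2)$ set
$$g_p=\ell_p^*g,\qquad u^p=u_{g_p}\circ\ell_p^{-1}.$$
The $u^p$ are sections of the bundle of $g$, each with two singular points. It suffices to find $p$ with $o(g_p)=0$.

Let a dot denote differentiation in $p$ along a left-invariant field, and let $\xi$ be the right-invariant field with the same value at the identity. By elliptic regularity, $u^p$ is $C^1$ in $p$ with values in $C^2_{\rm loc}$ away from its singular points. If $\rho_p$ is the distance to those points, then
\begin{equation}\label{dotbound}
|\nabla u^p|+|\dot u^p|\leq C/\rho_p.
\end{equation}
As $g\to g_0$ in $C^5$, we have $\dot g_p\to0$ in $C^4$. Hence
\begin{equation}\label{dotlimit}
\dot u^p\circ\ell_p\longrightarrow-du(\xi)
\end{equation}
uniformly in $p$, on the support of $\mathcal O$.

\emph{Step 2: the action.} By \eqref{permute}, each K\"ahler form $\omega_a=\langle I_a\cdot,\cdot\rangle$ is a Lie derivative of another, and so is exact. Averaging over $\SO(3)$ gives primitives $\alpha_a$ which transform in the same way as the $\omega_a$. The function $\sum\alpha_a(\nabla_{v_a}u')$ of a section $u'$ is then independent of the frame. For a variation $\dot u'$, its derivative is
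$$-\langle\mathfrak F_g(u'),\dot u'\rangle+\operatorname{div}\Big(\sum_a\alpha_a(\dot u')\,v_a\Big).$$
This is checked at a point by choosing a frame whose connection form vanishes there.

Define
$$\mathcal A(p)=\int_{\Sph^3}\sum_a\alpha_a(\nabla_{v_a}u^p)\,dV_g,$$
which converges by \eqref{dotbound}. Insert in the integral a cut-off function which vanishes for $\rho_p\leq\epsilon$ and equals $1$ for $\rho_p\geq2\epsilon$. Its derivatives in space and in $p$ are $O(1/\epsilon)$, and are supported in a set of volume $O(\epsilon^3)$. By \eqref{dotbound}, they contribute $O(\epsilon)$ to the derivative of the integral, uniformly in $p$. Letting $\epsilon\to0$ shows that $\mathcal A$ is $C^1$, with
$$\dot{\mathcal A}(p)=-\int_{\Sph^3}\big\langle\mathfrak F_g(u^p),\dot u^p\big\rangle\,dV_g.$$

Since $\SU(2)$ is compact, $\mathcal A$ has a critical point $p$. By \eqref{dotlimit}, the derivative of $\mathcal A$ at $p$ is obtained by applying to $o(g_p)$ a small perturbation of the nondegenerate pairing between $\mathcal O$ and $\mathcal K$. Hence $o(g_p)=0$ when $g$ is close enough to $g_0$, and $u^p$ is the required Fueter section.
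\end{proof}

\end{document}
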